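\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Exp}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\om}{\omega}
\newcommand{\omin}{\omega^{\min}}
\newcommand{\omax}{\omega^{\max}}
\newcommand{\vr}{\varrho}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\av}[1]{\langle #1\rangle}

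\title{Does a second class particle keep its speed?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a strong law of large numbers for the second class particle in one-dimensional nearest neighbor attractive particle systems with bounded rates, started from a step profile. Bal\'azs and Nagy identified the limit of the rescaled position in distribution. We show that the limit exists almost surely for misanthrope processes, whether or not their flux is concave. The same holds for every attractive system with bounded rates, unless its Riemann solution is strictly monotone and singular on some interval. From the fully packed step we obtain convergence in probability without this proviso. The proof uses no exact formulas and no last passage representation. Its main step is that, inside a rarefaction fan, the height function depends on the initial configuration only through an error that stays bounded for all time.
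\end{abstract}

\section{Introduction}

A second class particle is the single discrepancy between two coupled copies of a conservative particle system. On large scales it is expected to travel along a characteristic of the hydrodynamic equation. If the initial density has a step that opens into a rarefaction fan, then a continuum of characteristics leaves the origin. Ferrari and Kipnis \cite{FK} found the limit law of the velocity in this situation for the totally asymmetric simple exclusion process (TASEP). Bal\'azs and Nagy \cite[Theorem 1]{BN} found it for attractive systems with bounded occupation numbers and for misanthrope processes with bounded rates. With densities $\vr$ on the left and $\la$ on the right and a suitable initial distribution, they showed that the position $Q(t)$ satisfies
\begin{equation}\label{eq:weak}
\lim_{t\to\infty}\hat\Prob\{Q(t)/t\le v\}=\frac{\vr-u(v)}{\vr-\la}
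\end{equation}
at continuity points of $u$, the entropy solution at time one. This describes one time only. It leaves open whether the particle selects a characteristic or keeps wandering across the fan.

We show that $Q(t)/t$ converges almost surely. For misanthrope processes with bounded rates the result is unconditional. It covers partially asymmetric models, and fans that are interrupted by shocks. For a general attractive system we need a weak regularity property of $u$, which can fail only if $u$ is strictly monotone with zero derivative almost everywhere on some interval. We know of no system in which this happens, but we have not been able to rule it out. Without the property we prove convergence in probability from the fully packed step.

The argument compares the height function with the one that grows from a slightly narrower step. The minimum of their difference never decreases, and it is attained inside the narrow fan. It must increase whenever the second class particle crosses that fan and comes back. So it suffices to show that the minimum stays bounded. Our hydrodynamic estimate only bounds it by $t^{6/7}$. To do better we use two barriers, started from steps that are shifted by time $n$ forward and backward along a ray. Up to a small correction their laws are time shifts of each other, and this forces them to come within $O(n^{6/7})$ of each other somewhere at \emph{every} later time. Such barriers turn a bound on one region into a smaller bound on a slightly smaller region. Iterating over $n$ brings the bound down to a constant.

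\bigskip
\noindent\emph{Earlier results.}
Almost sure convergence in the fan of TASEP is due to Mountford and Guiol \cite{MG}. Proofs through last passage percolation, also for more general initial data, are in \cite{FP,FMP,CP}. A mapping to exclusion gives the constant rate totally asymmetric zero range process \cite{Go,ABGM}. Aggarwal, Corwin and Ghosal \cite{ACG} settled the asymmetric simple exclusion process (ASEP) from the packed step, and Drillick and Haunschmid-Sibitz \cite{DHS} the stochastic six-vertex model. Both works combine integrable tail estimates with a coupling special to the model. Recently Bufetov and Dordzhiev \cite{BD} obtained convergence in distribution for ASEP from arbitrary rarefaction data. For shocks and equilibrium see \cite{Re,Se01,BKS}. To our knowledge, all earlier almost sure results in a fan rely on exact solvability or on a last passage structure.

Several of our tools adapt known ideas. Concentration by martingale differences follows Kesten \cite{Ke}; see Chatterjee \cite{Ch} for monotone growth models. The passage from flat to step data is the error estimate for monotone schemes of Crandall and Lions \cite{CL}. Averaging along a ray is familiar from Busemann functions in first passage percolation \cite{Ho,DH}. Lemma \ref{lem:comp} is a discrete lap number principle \cite{Ma}, and the descent through scales is in the spirit of \cite{AL}.

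\bigskip
\noindent\emph{Organization of the paper.}
Section \ref{sec:models} describes the models and Section \ref{sec:main} states the main results. Section \ref{sec:add} contains the statements on height functions that lie behind them. The hydrodynamic estimates are collected in Section \ref{sec:hydro}, and examples in Section \ref{sec:ex}. All proofs are in Section \ref{sec:proofs}.

\section{Models}\label{sec:models}

\subsection{State space and initial distribution}

Occupation numbers take values in an interval $\Ic\subset\Z$ with endpoints $-\infty\le\omin<\omax\le\infty$. We fix densities $\vr>\la$. The case $\vr<\la$ reduces to this one by reflecting the lattice, which preserves our class of models.

\begin{assumption}\label{as:nu}
The probability measures $\nu^\vr$ and $\nu^\la$ on $\Ic$ have means $\vr$ and $\la$ and finite variances, and $\nu^\vr$ stochastically dominates $\nu^\la$.
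\end{assumption}

Under the law $\hat\Prob$ introduced in \cite{BN}, the initial variables $\eta_i$ are independent. They have law $\nu^\vr$ for $i<0$ and $\nu^\la$ for $i>0$, while
\[
\hat\Prob\{\eta_0=y\}=\frac{\nu^\la(\{z\le y\})-\nu^\vr(\{z\le y\})}{\vr-\la}.
\]
The second configuration $\om$ is $\eta$ with one more particle at the origin.

A \emph{height function} of a configuration $\om$ is a map $h:\Z\to\Z$ with $\om_i=h(i-1)-h(i)$. For a compact interval $I$ we define the \emph{wedge}
\[
w_I(x)=\max_{r\in I}(-rx).
\]
A configuration \emph{has densities} $(\vr,\la)$ if $h(x)=w_{[\la,\vr]}(x)+o(|x|)$ as $|x|\to\infty$. This holds $\hat\Prob$-a.s.

\subsection{Dynamics of the models}

A particle jumps from $i$ to $i+1$ at rate $p(\om_i,\om_{i+1})$, and from $i+1$ to $i$ at rate $q(\om_i,\om_{i+1})$. These jumps change $h(i)$ by $+1$ and $-1$, respectively. Jumps that would take an occupation number out of $\Ic$ have rate zero. Throughout the paper the rates are \emph{bounded} and \emph{attractive}: $p$ is nondecreasing in its first and nonincreasing in its second argument, and the reverse holds for $q$. After a linear change of time, $p,q\le\frac12$.

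We extend $p$ and $q$ to $\Z^2$ by moving each argument to the nearest point of $\Ic$. The extended rates are bounded and attractive, and the evolution of configurations in $\Ic^\Z$ is unchanged. Thus every map $\Z\to\Z$ may serve as a height function.

Each $i\in\Z$ carries an independent rate one Poisson process of \emph{marks} on the time axis $\R$. Each mark has an independent uniform label $U\in[-\frac12,\frac12]$. At a mark, $h(i)$ increases by one if $0<U<p(\om_i,\om_{i+1})$, and decreases by one if $-q(\om_i,\om_{i+1})<U<0$. On a bounded time interval, the sites without marks cut $\Z$ into finite blocks. So this defines the evolution of all height functions at once, in the basic coupling. For real-valued $f$ we write $S_{s,t}f$ for the state at time $t$ started from $\fl f$ at time $s$. A family $t\mapsto S_{s,t}f$, possibly with a real constant added, is called a \emph{solution}.

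\subsection{Second class particles}

Let $\om$ and $\eta$ differ by one particle. By attractiveness they do so at all times. Their height functions $f'$ and $f$ can be normalized so that
\begin{equation}\label{eq:Q}
f'_t(x)-f_t(x)=\ind\{x<Q(t)\},
\end{equation}
where $Q(t)$ is the position of the second class particle. It moves by one step at a time, and only at marks of $Q-1$ or $Q$. Hence its jumps are dominated by a Poisson process of rate two.

\section{Main results}\label{sec:main}

Let $G$ be the hydrodynamic flux, constructed in Section \ref{sec:hydro}. Let $u(v)$ be the largest maximizer of $r\mapsto G(r)-rv$ on $[\la,\vr]$. The function $u$ is nonincreasing and left-continuous. It is the classical formula for the entropy solution at time one of $\partial_tu+\partial_xG(u)=0$ with the step initial datum.

\begin{definition}
A point $v$ is \emph{regular} if there is $C<\infty$ such that
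\[
|u(v+2\eps)-u(v+\eps)|\ge|\eps|^C
\]
for all sufficiently small $\eps\neq0$ of either sign.
\end{definition}

\begin{assumption}\label{as:reg}
Every open interval on which $u$ is strictly decreasing contains a regular point.
\end{assumption}

Any point where $u$ has a finite nonzero derivative is regular. So the assumption can fail only if $u$ is strictly decreasing and singular on some interval.

The assumption also holds whenever $G$ has a locally H\"older continuous derivative on $(\la,\vr)$. Indeed, in an open interval of strict decrease we have $\la<u<\vr$, and hence $G'(u(v))=v$. Then $|\eps|\le C|u(v+2\eps)-u(v+\eps)|^\alpha$ locally, for some $\alpha>0$. In particular the assumption holds for misanthrope processes, see Section \ref{sec:ex}.

\begin{theorem}[Strong law for the second class particle]\label{thm:main}
Consider an attractive system with bounded rates under Assumptions \ref{as:nu} and \ref{as:reg}. Then
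\[
V=\lim_{t\to\infty}\frac{Q(t)}t\quad\text{exists $\hat\Prob$-almost surely},
\]
and $\hat\Prob\{V\le v\}=(\vr-u(v))/(\vr-\la)$ at every continuity point $v$ of $u$.
\end{theorem}

Occupation numbers may be unbounded, and the marginals need not be stationary. The part of the theorem that concerns the fan needs no randomness in the initial data.

\begin{theorem}[Arbitrary initial configurations]\label{thm:arb}
Let $a<b$ be regular points. Almost surely, there is no initial configuration with densities $(\vr,\la)$, and no initial position of the second class particle, for which
\[
\liminf_{t\to\infty}Q(t)/t<a\quad\text{and}\quad\limsup_{t\to\infty}Q(t)/t>b.
\]
\end{theorem}

The last of the main results does not use Assumption \ref{as:reg}.

\begin{theorem}[The packed step]\label{thm:packed}
Consider any attractive system with $\Ic$ finite, and let $\vr=\omax$ and $\la=\omin$. Then $Q(t)/t$ converges in $\hat\Prob$-probability, and the limit has the law in \eqref{eq:weak}.
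\end{theorem}

\section{Additional results}\label{sec:add}

\subsection{Contact with a narrower fan}

The following statement is the core of the paper.

\begin{proposition}\label{prop:contact}
Let $a<b$ be regular points, $J=[u(b+),u(a)]$ and $g_t=S_{0,t}w_J$. Then $J\subset(\la,\vr)$. For each sufficiently small $\delta>0$ the following holds almost surely. If $f$ is a solution with
\begin{equation}\label{eq:class}
w_{[\la+\delta,\vr-\delta]}-C\le f_0\le w_{[\la-\delta,\vr+\delta]}+C
\end{equation}
for some $C<\infty$, then
\begin{enumerate}[(i)]
\item $\min_x(f_t(x)-g_t(x))$ is finite and eventually constant in $t$;
\item for every $\eps>0$, $\inf\{f_t(x)-g_t(x):x/t\notin(a-\eps,b+\eps)\}\to\infty$ as $t\to\infty$.
\end{enumerate}
\end{proposition}

Every height function with densities $(\vr,\la)$ satisfies \eqref{eq:class}.

\subsection{The current inside the fan}

Two height functions with the same densities may differ initially by any $o(|x|)$ amount. Inside the fan only a bounded part of this difference is ever seen.

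\begin{theorem}[The fan forgets its initial data]\label{thm:forget}
Let $a\le b$, and suppose that each of $(-\infty,a)$ and $(b,\infty)$ contains two regular points. Almost surely, any two solutions $f,\tilde f$ whose initial configurations have densities $(\vr,\la)$ satisfy
\[
\sup_{t\ge0}\ \sup_{x\in\Z\cap[at,bt]}|f_t(x)-\tilde f_t(x)|<\infty .
\]
\end{theorem}

Consequently, any limit theorem for the current along such a ray, on a diverging scale, transfers from one initial condition with these densities to all the others.

\section{Hydrodynamics}\label{sec:hydro}

Hydrodynamic limits of attractive systems are well established \cite{Re91,BGRS}. We need a polynomial rate, and we derive it directly. Put $L_r(x)=-rx$.

\begin{proposition}\label{prop:flux}
There is a $2$-Lipschitz function $G:\R\to\R$ such that, for each $\eps>0$,
\[
|\Exp S_{0,t}L_r(x)+rx-tG(r)|\le C_\eps(1+t)^{1/2+\eps}\qquad(r\in\R,\ x\in\Z,\ t\ge0).
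\]
If a translation-invariant product measure with mean $r$ and finite variance is stationary, then $G(r)$ is the mean of $p(\om_0,\om_1)-q(\om_0,\om_1)$ under it.
\end{proposition}

For a compact interval $I$ set
\[
H_I(x,t)=\max_{r\in I}\,(tG(r)-rx).
\]
This function is convex and homogeneous of degree one, and
\begin{equation}\label{eq:sub}
H_I(x,0)=w_I(x),\qquad H_I(x,t)\le H_I(y,t)+w_I(x-y).
\end{equation}
For $|x|>2t$ the maximum is attained at an endpoint of $I$. The derivative of $H_{[\la,\vr]}(\cdot,1)$ is $-u$ almost everywhere.

Let $\Cc$ be the class of functions $\Theta$ with $|\Theta(x)-\Theta(y)|\le|x-y|^{1/2}$ for all $x,y$, and let
\[
\phi(x)=(|x|^{1/50}-2)^+ .
\]

\begin{proposition}\label{prop:rate}
For each compact interval $I$ and each integer $n\ge1$ there is a random variable $R_n\ge0$ with $\Exp R_n\le C_In^{6/7}$ such that
\[
|S_{0,t}(w_I+\Theta)(x)-H_I(x,t)-\Theta(x)|\le R_n+\phi(x)
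\]
for all $t\in[0,n]$, $x\in\Z$ and $\Theta\in\Cc$.
\end{proposition}

The proof of Theorem \ref{thm:main} rederives \eqref{eq:weak} with our $u$. Hence our $u$ agrees with that of \cite{BN} in the cases treated there.

\section{Particular examples}\label{sec:ex}

\paragraph{Misanthrope processes}
These systems \cite{CT,BN} have stationary product measures whose marginals form an exponential family. Let $(\la,\vr)$ lie in the range of densities of that family. The density is a smooth function of the chemical potential with positive derivative, and the mean of the bounded function $p-q$ is smooth as well. By Proposition \ref{prop:flux}, $G$ is smooth on $(\la,\vr)$. So Theorem \ref{thm:main} holds with no further condition.

This includes zero range processes with any bounded nondecreasing rate function and any asymmetry. It also includes the $2$-type model of \cite{BNTT}, in which a shock can sit between two fans. There the particle either keeps the speed of the shock or keeps the speed of a single characteristic of one of the fans.

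\paragraph{Simple exclusion}
For ASEP with a drift to the right, $G(r)=\gamma r(1-r)$ with $\gamma>0$. The fan is $[\gamma(1-2\vr),\gamma(1-2\la)]$, and all its interior points are regular. Theorem \ref{thm:main} gives the strong law for all two-sided Bernoulli data. The case $\vr=1$, $\la=0$ is the theorem of \cite{ACG}.

Now take an arbitrary initial configuration with densities $(\vr,\la)$. By Theorem \ref{thm:arb}, the projection of $Q(t)/t$ onto the fan converges almost surely. By \cite{BD}, $Q(t)/t$ has a weak limit supported in the fan. Therefore $Q(t)/t$ converges in probability, and it converges almost surely on the event that the limit is interior to the fan.

\paragraph{$K$-exclusion}
For $K\ge2$ the flux is not explicit \cite{Se99}, and we have not verified Assumption \ref{as:reg}. Theorem \ref{thm:packed} applies unconditionally, for every asymmetry.

\section{Proofs}\label{sec:proofs}

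Constants $C<\infty$ and $c>0$ may change from line to line. They never depend on $n$, $k$, $t$, $T$ or $x$.

\subsection{Comparison and hydrodynamics}

Call a function on $\Z$ \emph{V-shaped} if all its sublevel sets are intervals.

\begin{lemma}\label{lem:comp}
Let $D_t$ be the difference of two solutions.
\begin{enumerate}[(a)]
\item At a mark at $x$, the value $D(x)$ changes by at most one. The new value lies between the minimum and the maximum of the old values at $x-1,x,x+1$.
\item $\inf_xD_t(x)$ is nondecreasing and $\sup_xD_t(x)$ is nonincreasing in $t$. If $D$ is nonincreasing, nondecreasing or V-shaped in $x$, it remains so.
\item For $s\le t$ and $x\in\Z$ there is a variable $\xi=\xi_{s,t}(x)$, determined by the marks in $(s,t]$, such that for all $f$, $g$ and $t'\in[s,t]$,
\[
S_{s,t'}f(x)-S_{s,t'}g(x)\le1+\max_{|y-x|\le\xi}(f(y)-g(y)).
\]
It is the maximum of two Poisson variables with mean $t-s$.
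\end{enumerate}
\end{lemma}

\begin{proof}
At a mark all solutions that move do so in the same direction. Suppose that two integer-valued height functions satisfy $f\le g$ at $x-1,x,x+1$. If $f(x)<g(x)$, the order at $x$ survives the mark. If $f(x)=g(x)$, then $f$ has at most as many particles as $g$ at $x$, and at least as many at $x+1$. So its rate $p$ is no larger and its rate $q$ is no smaller, and the order survives again. The dynamics commutes with adding integers, so (a) follows.

By (a), a mark can remove from a set $\{D\le d\}$ only a site adjacent to its complement, and can add only a site adjacent to the set. This gives (b) when only finitely many sites carry marks. A pointwise limit gives the general case.

For (c), run backward in time from $(x,t)$, starting with the interval $\{x\}$. Move each endpoint outward by one whenever it meets a mark. The values at $x$ up to time $t$ depend only on the initial values in the final interval. Now apply (b); the term $1$ accounts for rounding.
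\end{proof}

We will use the following elementary bound. If $\xi$ is independent of the family $(Z_y)$ and $m'\ge m$, then
\begin{equation}\label{eq:max}
\Big\|\max_{|y-x|\le\xi}|Z_y|\Big\|_m\le\big(\Exp(2\xi+1)\big)^{1/m'}\sup_y\|Z_y\|_{m'} .
\end{equation}

\begin{lemma}\label{lem:conc}
For $m\ge2$ and $\eps>0$, uniformly in deterministic $f$ and in $x$,
\[
\|S_{0,t}f(x)-\Exp S_{0,t}f(x)\|_m\le C_{m,\eps}(1+t)^{1/2+\eps}.
\]
\end{lemma}

\begin{proof}
Reveal the marks in successive time slabs of length at most one. Resampling one slab changes the height at $y$, at the end of that slab, by at most $Z_y$. Here $Z_y$ counts the old and the new marks at $y$, so it is Poisson with mean at most $2$. By Lemma \ref{lem:comp}(c), $S_{0,t}f(x)$ changes by at most $1+\max_{|y-x|\le\xi}Z_y$, where $\xi$ depends only on later marks. By \eqref{eq:max} each martingale difference has $L^m$ norm at most $C(1+t)^\eps$. Burkholder's inequality concludes the proof.
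\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flux}]
We may take $\eps<\frac12$. Let $\alpha_r(t)=\Exp S_{0,t}L_r(0)$. Translation invariance and Lemma \ref{lem:comp}(b) give $|\Exp S_{0,t}L_r(x)+rx-\alpha_r(t)|\le1$. Compare $S_{0,s}L_r$ with $L_r+\alpha_r(s)$ and run both for a further time $t$. Lemma \ref{lem:comp}(c), Lemma \ref{lem:conc} and \eqref{eq:max} yield
\[
|\alpha_r(s+t)-\alpha_r(s)-\alpha_r(t)|\le C(1+s+t)^{1/2+\eps}.
\]
Hence $\lim_j2^{-j}\alpha_r(2^jt)$ exists, lies within $C(1+t)^{1/2+\eps}$ of $\alpha_r(t)$, and is additive in $t$. Its absolute value is at most $t$, so it has the form $tG(r)$. Lemma \ref{lem:comp}(c) gives $|\alpha_r(t)-\alpha_{r'}(t)|\le1+2t|r-r'|$, so $G$ is $2$-Lipschitz.

Now start from a stationary product measure, with $h_0(0)=0$. Then $\Exp h_t(0)=t\,\Exp(p-q)$. By Lemma \ref{lem:comp}(c) and Doob's inequality,
\[
|\Exp h_t(0)-\alpha_r(t)|\le1+\Exp\max_{|y|\le\xi}|h_0(y)+ry|\le C(1+t)^{1/2}.\qedhere
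\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rate}]
Write $w=w_I$, $H=H_I$ and $h_t=S_{0,t}w$, and let $t\le n$. Since $w\ge L_r$ for all $r\in I$, Proposition \ref{prop:flux} gives $\Exp h_t(x)\ge H(x,t)-Cn^{1/2+\eps}$.

For the upper bound let $\hat G$ be the least concave majorant of $G$ on $I$. With $\ell=n^{5/6}$ put
\[
\tilde H(x,t)=\max_{r\in I}\,(t\hat G(r)-rx-\ell r^2),\qquad
\beta(t)=\sup_x\,(\Exp h_t(x)-\tilde H(x,t)).
\]
Then $\tilde H\le H$ and $\beta(0)\le C\ell$. Fix $(x,t)$, and let $r$ be the maximizer there. By strong concavity, the value at any $r'\in I$ is at most $\tilde H(x,t)-\ell(r'-r)^2$. Therefore
\begin{align*}
\tilde H(y,t)&\le\tilde H(x,t)-r(y-x)+(y-x)^2/(4\ell),\\
\tilde H(x,t+\tau)&\ge\tilde H(x,t)+\tau G(r).
\end{align*}
Let $0<\tau\le n^{2/3}$, $\xi=\xi_{t,t+\tau}(x)$ and $Z_y=h_t(y)-\Exp h_t(y)$. For $|y-x|\le\xi$,
\[
h_t(y)\le L_r(y)+rx+\tilde H(x,t)+\beta(t)+\xi^2/(4\ell)+|Z_y|.
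\]
Apply Lemma \ref{lem:comp}(c) and take expectations. Proposition \ref{prop:flux}, Lemma \ref{lem:conc} and \eqref{eq:max} give
\[
\beta(t+\tau)\le\beta(t)+Cn^{4/3}/\ell+Cn^{1/2+\eps}.
\]
After at most $\lceil n^{1/3}\rceil$ steps we obtain $|\Exp h_t(x)-H(x,t)|\le Cn^{5/6+\eps}$ for all $x$ and all $t\le n$.

Set
\[
N_x=\sup_{t\le n}|h_t(x)-H(x,t)|+2+\xi_{0,n}(x)^{1/2}.
\]
By Lemma \ref{lem:comp}(c), $N_x$ bounds the left-hand side of the proposition for all $t\le n$ and $\Theta\in\Cc$. Use Lemma \ref{lem:conc} at integer times, and the number of marks at $x$ in between. This gives $\|N_x\|_m\le C_mn^{0.85}$ for every $m$. Take
\[
R_n=n^{6/7}+\sum_xN_x\ind\{N_x>n^{6/7}+\phi(x)\}.
\]
The mean of the sum is at most
\[
C_m\,n^{0.85m-\frac67(m-101)}\sum_x(1+\phi(x))^{-100}.
\]
Since $0.85<6/7$, this is bounded in $n$ when $m$ is large.
\end{proof}

\subsection{Barriers}\label{sec:barriers}

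Fix regular points $a<b$. Regularity implies $u(v)>u(a)$ for $v<a$, and $u(v)<u(b+)$ for $v>b$. Hence $J\subset(\la,\vr)$. For $v\in[a,b]$, all maximizers of $G(r)-rv$ over $[\la,\vr]$ lie in $J$. By compactness the same is true over
\[
I=[\la_*,\vr_*]:=[\la-\delta,\vr+\delta]
\]
if $\delta$ is small. We also require $J\subset(\la+\delta,\vr-\delta)$. Write $w=w_I$, $H=H_I$ and $\kappa(v)=H(v,1)$. Then $[a,b]\subset[-2,2]$, and for $v\in[a,b]$,
\begin{equation}\label{eq:inner}
\kappa(v)=H_J(v,1)=G(u(v))-vu(v)\ge c+\max_{r\in\{\la_*,\vr_*\}}(G(r)-rv).
\end{equation}

Our barriers must dominate the rare large fluctuations far from the origin, so we will raise and lower the wedge by $\phi$. To make this cheap we first randomize the wedge. For $k\ge2$ let
\[
\psi_k(x)=\min\{1,(|x|^{1/50}-k)^+\},\qquad A_k=k^{20},\qquad\Psi_k=\sum_{j=2}^kA_j\psi_j .
\]
Then $\phi=\sum_k\psi_k$. Any sum $\sum_kc_k\psi_k$ with $|c_k|\le2A_k$ has derivative at most $\frac12|x|^{-1/2}$ in absolute value, so it belongs to $\Cc$. In particular $0\le\Psi_k(x)\le\min\{|x|^{1/2},k^{21}\}$.

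Let the variables $\theta_k$ be uniform on $\{0,\dots,A_k-1\}$, independent of each other and of the marks. Put
\[
\Theta=\sum_k\theta_k\psi_k,\qquad W=w+\Theta,\qquad h_t=S_{0,t}W .
\]
For $v\in[a,b]$ and an integer $n\ge1$, let $z=\fl{vn}$ and define the \emph{barriers}
\begin{align*}
h^+_t&=S_{n,t}\big[(W+\phi)(\cdot-z)\big]+n\kappa(v)&&(t\ge n),\\
h^-_t&=S_{-n,t}\big[(W-\phi)(\cdot+z)\big]-n\kappa(v)&&(t\ge0).
\end{align*}

From now on $\Ec_n$ denotes a nonnegative random variable with $\Exp\Ec_n\le Cn^{6/7}$. It may change from line to line, but it does not depend on $x$, $t$ or $T$. Constants are uniform in $v\in[a,b]$.

Let
\[
d(x)=n\kappa(v)+w(x-vn)-H(x,n).
\]
By \eqref{eq:sub}, $d\ge0$. By \eqref{eq:inner}, $d(x)\ge cn$ for $|x|>2n$. The definition of $h^+$, and Proposition \ref{prop:rate} translated to the point $(-z,-n)$, give
\begin{align}
h^+_n(x)&\ge H(x,n)+d(x)+\Theta(x)+\phi(x)-C\sqrt n,\label{eq:plus}\\
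h^-_0(x)&\le W(x)-d(x+vn)+\Ec_n.\label{eq:minus}
\end{align}
With Proposition \ref{prop:rate} and Lemma \ref{lem:comp}(b) it follows that
\begin{equation}\label{eq:sand}
h^-_t-\Ec_n\le h_t\le h^+_t+\Ec_n\qquad(t\ge n).
\end{equation}

\begin{lemma}\label{lem:touch}
For each $t\ge n$ there is a site $x$ with $h^+_t(x)-h^-_t(x)\le\Ec_n$.
\end{lemma}

\begin{proof}
Fix an integer $T\ge2$. For a process $F$ put
\[
\av F=\frac1T\sum_{t=T+1}^{2T}\Exp F_t(\fl{vt}).
\]
For an initial profile $f$, let $\av f$ denote this average for the process $S_{0,t}f$. The quantity $\Lambda=\av{W+\phi}-\av{W-\phi}$ is finite and nonnegative. We will bound it uniformly in $T$.

\emph{Step 1: time shifts.} We claim that
\begin{equation}\label{eq:step1}
\av{h^+}-\av{h^-}\le\Lambda+Cn^{6/7}\qquad(n\le T/2).
\end{equation}
Let $\gamma^\pm(t)=\Exp S_{0,t}(W\pm\phi)(\fl{vt})-t\kappa(v)$. By Proposition \ref{prop:rate}, $|\gamma^\pm(t)|\le CT^{6/7}$ for $t\le3T$. The profiles $W\pm\phi$ are uniformly Lipschitz, so moving the observation site by one changes these means by $O(1)$. Invariance of the marks under space-time shifts then gives
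\[
\Exp h^\pm_t(\fl{vt})=t\kappa(v)+\gamma^\pm(t\mp n)+O(1).
\]
Shifting the averaging window by $n$ costs at most $CnT^{-1/7}\le Cn^{6/7}$. This proves \eqref{eq:step1}.

\emph{Step 2: bounded perturbations.} We claim that
\begin{equation}\label{eq:step2}
\Delta_k:=\av{W+\Psi_k}-\av{W-\Psi_k}\le\Lambda+Ck^{18}.
\end{equation}
In this step take $n=\lceil k^{21}/c\rceil$, with $c$ from the lower bound on $d$. If $n>T/2$, then Proposition \ref{prop:rate} gives $\Delta_k\le CT^{6/7}\le Ck^{18}$. Suppose that $n\le T/2$. Considering $|x|\le4n$ and $|x|>4n$ separately, we see that
\[
\Psi_k(x)\le2\sqrt n+\min\{d(x),d(x+vn)\}.
\]
So \eqref{eq:plus}, \eqref{eq:minus} and Proposition \ref{prop:rate} give
\[
S_{0,n}(W+\Psi_k)\le h^+_n+\Ec_n,\qquad W-\Psi_k\ge h^-_0-\Ec_n .
\]
These inequalities persist in time, and \eqref{eq:step2} follows from \eqref{eq:step1}.

\emph{Step 3: the cost of $\phi$.} Let $\theta'_k=\theta_k+1\bmod A_k$, and let $W'$ be the corresponding profile. It has the law of $W$, and
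\[
W+\phi=W'+\sum_{k:\,\theta'_k=0}A_k\psi_k .
\]
Almost surely the sum has finitely many terms. Let $W^{(k)}$ be $W'$ with $\theta'_k$ replaced by an independent copy. If $k$ is the largest index with $\theta_k'=0$, then
\[
W^{(k)}-\Psi_k\le W'\le W+\phi\le W^{(k)}+\Psi_k .
\]
Consequently
\[
S_{0,t}(W+\phi)-S_{0,t}W'\le\sum_k\ind\{\theta'_k=0\}\big[S_{0,t}(W^{(k)}+\Psi_k)-S_{0,t}(W^{(k)}-\Psi_k)\big].
\]
The profile $W^{(k)}$ has the law of $W$ and is independent of $\theta'_k$. Hence $\av{W+\phi}-\av W\le\sum_k\Delta_k/A_k$. The same argument with $\theta_k-1\bmod A_k$ gives the same bound for $\av W-\av{W-\phi}$. By \eqref{eq:step2},
\[
\Lambda\le2\sum_{k\ge2}k^{-20}(\Lambda+Ck^{18})\le\Lambda/2+C .
\]
Thus $\Lambda\le C$ for all $T$.

\emph{Step 4: all times.} Return to the given $n$. The process $\mu_t=\inf_x(h^+_t(x)-h^-_t(x))$ is nondecreasing, and $\mu_n\ge-\Ec_n$ by \eqref{eq:sand}. For $T\ge2n$,
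\[
\Exp\mu_T\le\av{h^+}-\av{h^-}\le Cn^{6/7}.
\]
Monotone convergence gives $\Exp\,(\sup_t\mu_t)^+\le Cn^{6/7}$. The infimum defining $\mu_t$ is attained, since the values lie in a translate of $\Z$.
\end{proof}

\subsection{Descent through the scales}

\begin{proof}[Proof of Proposition \ref{prop:contact}]
We keep the notation of Section \ref{sec:barriers}. The main task is to prove
\begin{equation}\label{eq:goal}
\sup_{t\ge0}\,\inf_x\,(h_t(x)-g_t(x))<\infty\quad\text{a.s.}
\end{equation}

\emph{Step 1: scales and regions.} For large $k$ put
\[
n_k=2^{k^2},\quad\eps_k=8^{-k},\quad\ell_k=\eps_kn_k/8,\quad a_k=a+\eps_k,\quad b_k=b-\eps_k .
\]
For $t\le n_k$ let $X_k(t)=\fl{a_kt}$ and $Y_k(t)=\fl{b_kt}$. For $t>n_k$ let $X_k(t)$ and $Y_k(t)$ be sites given by Lemma \ref{lem:touch} with $n=n_k$, for $v=a_k$ and $v=b_k$ respectively. Let $\Gamma_k(t)$ be the set of sites between $X_k(t)$ and $Y_k(t)$, endpoints included.

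Since $H=H_J$ on the sector between the rays $a$ and $b$, Proposition \ref{prop:rate} gives
\begin{equation}\label{eq:early}
h_t(x)-g_t(x)\le\Ec_{n_k}\qquad(t\le n_k,\ at-1\le x\le bt).
\end{equation}
Put $\vr_k=u(a+\eps_k/2)$ and $\la_k=u(b-\eps_k/2)$. Regularity of $a$ and $b$ gives
\begin{equation}\label{eq:M}
M_k:=\ell_k\min\{u(a+\eps_k/4)-\vr_k,\ \la_k-u(b-\eps_k/4)\}\ge2^{-Ck}n_k .
\end{equation}

\emph{Step 2: a comparison solution for each scale.} Fix $k$, write $\ell=\ell_k$, and set
\[
V^1(x)=(\vr_*-\vr_k)\min\{(-x)^+,\ell\},\qquad V^2(x)=(\la_k-\la_*)\min\{x^+,\ell\}.
\]
Let $F^1$, $F^2$ and $F$ be the solutions started at time $0$ from $h_0-\fl{V^1}$, $h_0-\fl{V^2}$ and $h_0-\fl{V^1}-\fl{V^2}$. By Lemma \ref{lem:comp}(b), at all times $h-F^1$ is nonincreasing in $x$ and $h-F^2$ is nondecreasing. Moreover $D:=h-F$ is nonnegative and V-shaped, and it dominates both of them. We claim that
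\begin{align}
D_t&\le\Ec_{n_k}&&\text{on }\Gamma_k(t),&&t>n_k,\label{eq:small}\\
D_t&\ge M_k-\Ec_{n_{k+1}}&&\text{on }(-\infty,X_{k+1}(t)]\cup[Y_{k+1}(t),\infty),&&t\ge n_k.\label{eq:large}
\end{align}

To prove \eqref{eq:small}, take the barriers with $n=n_k$ and $v\in\{a_k,b_k\}$. We have
\[
d(x+vn)=\min_{r\in I}\big\{w(x)+rx+n(\kappa(v)-G(r)+rv)\big\}.
\]
Let $v'=a+\eps_k/2$. Then $G(r)\le\kappa(v')+rv'$, and $\kappa(v)\ge\kappa(v')-\vr_k(v-v')$ because $\vr_k$ is a maximizer at $v'$. Since $n(v-v')\ge\ell$, it follows that
\[
n(\kappa(v)-G(r)+rv)\ge\ell\,(r-\vr_k)^+ .
\]
For $x\le0$ we also have $w(x)+rx=(\vr_*-r)|x|$. Hence $d(x+vn)\ge V^1(x)$ there. In the same way, with $v'=b-\eps_k/2$, we get $d(x+vn)\ge V^2(x)$ for $x\ge0$.

By \eqref{eq:minus}, $F\ge h^--\Ec_n$ at time $0$, and so at all times. With \eqref{eq:sand} this gives $D\le h^+-h^-+\Ec_n$ from time $n$ on. Thus $D_t\le\Ec_n$ at $X_k(t)$ and at $Y_k(t)$. Since $D_t$ is V-shaped, \eqref{eq:small} follows.

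To prove \eqref{eq:large}, take the barriers with $n=n_{k+1}$ and $v=a_{k+1}$. The function $w-V^1$ has slopes in $-I$ and equals $\vr_k\ell$ at $-\ell$. Therefore $w-V^1\le\vr_k\ell+w(\cdot+\ell)$. For $t\ge n_k$ we have $v+\ell/t\le a+\eps_k/4$. So \eqref{eq:sub} and $\kappa'=-u$ give
\begin{align*}
H(x+\ell,t)&\le t\kappa(v+\ell/t)+w(x-vt)\\
&\le t\kappa(v)-\ell\,u(a+\eps_k/4)+w(x-vt).
\end{align*}
By Proposition \ref{prop:rate}, translated by $\ell$, for $n_k\le t\le n$ and all $x$,
\begin{equation}\label{eq:F1}
F^1_t(x)\le t\kappa(v)+w(x-vt)+\Theta(x)+\phi(x)-M_k+\Ec_n .
\end{equation}
For these $t$ we also have $h_t(\fl{vt})\ge t\kappa(v)-\Ec_n$. Hence $h_t-F^1_t\ge M_k-\Ec_n$ at $X_{k+1}(t)$.

At $t=n$, \eqref{eq:F1} and \eqref{eq:plus} give $F^1\le h^+-M_k+\Ec_n$, and this persists. With \eqref{eq:sand},
\[
h_t-F^1_t\ge M_k-(h^+_t-h^-_t)-\Ec_n\qquad(t>n).
\]
So the same lower bound holds at $X_{k+1}(t)$ for $t>n$. Since $h-F^1$ is nonincreasing, we obtain the left half of \eqref{eq:large}. The right half is symmetric. It uses $v=b_{k+1}$ and
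\[
w-V^2\le-\la_k\ell+w(\cdot-\ell),\qquad t\kappa(v-\ell/t)\le t\kappa(v)+\ell\,u(b-\eps_k/4).
\]

\emph{Step 3: downward induction.} Three error variables at scale $n_k$ occur in \eqref{eq:early}, \eqref{eq:small} and \eqref{eq:large}. Let $e_k$ be their maximum, so that $\Exp e_k\le Cn_k^{6/7}$. Put $B_k=\fl{n_k^{9/10}}$. By Markov's inequality, the Borel--Cantelli lemma and \eqref{eq:M}, there is a.s.\ a finite $k_0$ such that
\begin{equation}\label{eq:good}
2e_k\le B_k\quad\text{and}\quad M_k-e_{k+1}>B_{k+1}\qquad(k\ge k_0).
\end{equation}
The rest of this step is deterministic. Fix $T$. We prove for all $k\ge k_0$ that
\begin{equation}\label{eq:ind}
h_t-g_t\le B_k\quad\text{on }\Gamma_k(t),\text{ for all }t\le T .
\end{equation}
For $t\le n_k$ this follows from \eqref{eq:early}. In particular \eqref{eq:ind} holds when $n_k\ge T$. Suppose now that $n_k<T$ and that \eqref{eq:ind} holds for $k+1$.

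With $F$ and $D$ from Step 2, let $\Sigma(t)=\{x:D_t(x)\le B_{k+1}\}$. By \eqref{eq:large} and \eqref{eq:good}, for $t\ge n_k$ this set lies strictly between $X_{k+1}(t)$ and $Y_{k+1}(t)$. So the induction hypothesis gives
\begin{equation}\label{eq:nbr}
g_t\ge h_t-B_{k+1}\quad\text{at all sites within distance one of }\Sigma(t),\quad n_k\le t\le T .
\end{equation}
We claim that
\begin{equation}\label{eq:inside}
F_t-g_t\le e_k\quad\text{on }\Sigma(t),\quad n_k\le t\le T .
\end{equation}
At $t=n_k$ this follows from $F\le h$ and \eqref{eq:early}. The sites without marks in $[n_k,T]$ cut $\Z$ into finite blocks, so it is enough to check that each single mark preserves \eqref{eq:inside}. Consider a mark at $(x,t)$ with $x\in\Sigma(t)$. There are two cases.
\begin{itemize}
\item If $x\notin\Sigma(t-)$, then $D_t(x)=B_{k+1}$ by Lemma \ref{lem:comp}(a). So $F_t(x)\le g_t(x)$ by \eqref{eq:nbr}.
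\item If $x\in\Sigma(t-)$, then just before the mark $F-g\le e_k$ holds at $x-1$, $x$ and $x+1$. At those of these sites that lie in $\Sigma$, this is \eqref{eq:inside}. At the others, $F<h-B_{k+1}\le g$ by \eqref{eq:nbr}. Lemma \ref{lem:comp}(a) now gives $F_t(x)-g_t(x)\le e_k$.
\end{itemize}
This proves \eqref{eq:inside}.

For $n_k<t\le T$, \eqref{eq:small} shows that $D_t\le e_k$ on $\Gamma_k(t)$. In particular $\Gamma_k(t)\subset\Sigma(t)$, and on $\Gamma_k(t)$,
\[
h_t-g_t=D_t+(F_t-g_t)\le2e_k\le B_k .
\]
This completes the induction. The index $k_0$ does not depend on $T$, and $\Gamma_{k_0}(t)$ is never empty. So \eqref{eq:goal} holds.

\emph{Step 4: conclusion.} Let $f$ satisfy \eqref{eq:class}. Then $w_J-C\le f_0\le W+C$. The infimum of $f_t-g_t$ is therefore finite, nondecreasing, and bounded above by \eqref{eq:goal}. Its values lie in a translate of $\Z$, which proves (i).

For (ii) let $I'=[\la+\delta,\vr-\delta]$ and $\chi(v)=H_{I'}(v,1)-H_J(v,1)$. On $(-\infty,a]$ the function $H_J(\cdot,1)$ is affine with slope $-u(a)$. Thus $\chi$ is convex there, and $\chi(a)=0$. For $v<a$ close to $a$ we have $u(v)\in I'$ and $u(v)>u(a)$, so $\chi(v)>0$. The same reasoning applies on $[b,\infty)$. Hence
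\[
H_{I'}(x,t)-H_J(x,t)\ge c(t+|x|)\quad\text{if }x/t\notin(a-\eps,b+\eps).
\]
Apply Proposition \ref{prop:rate} to $I'$ and to $J$, with $n=2^j$. Almost surely $R_{2^j}/2^j\to0$, and (ii) follows.
\end{proof}

Apart from the strict monotonicity of $u$ at $a$ and $b$, regularity was used only in \eqref{eq:M}.

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:arb}]
Work on the almost sure event of Proposition \ref{prop:contact}. The two height functions in \eqref{eq:Q} both satisfy \eqref{eq:class}. By (i),
\[
\min_x(f'_t-g_t)-\min_x(f_t-g_t)
\]
is eventually constant. Fix $\eps>0$. By (ii), for large $t$ both minima are attained only in $((a-\eps)t,(b+\eps)t)$. So the difference is $0$ if $Q(t)\le(a-\eps)t$, and it is $1$ if $Q(t)\ge(b+\eps)t$. These two cases cannot both occur at arbitrarily large times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:forget}]
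Choose regular points $a'<a''<a$ and $b<b'<b''$, and put
\[
J_1=[u(a''+),u(a')],\qquad J_2=[u(b''+),u(b')],\qquad J=[u(b''+),u(a')].
\]
Take $\delta$ small enough for both pairs in Proposition \ref{prop:contact}, and let $I=[\la-\delta,\vr+\delta]$. Let $\bar f$ and $\underline f$ be the solutions started from $\fl{w_I}$ and $\fl{w_I}-\fl{w_I-w_J}$. Their difference is V-shaped. As $J\subset(\la,\vr)$, both $f$ and $\tilde f$ lie between $\underline f-C$ and $\bar f+C$ for some finite $C$.

We have $\underline f_t\ge S_{0,t}w_{J_i}$ for $i=1,2$. Apply Proposition \ref{prop:contact} to $\bar f$, once for each pair. For all large $t$ it provides a site to the left of $at$ and a site to the right of $bt$ at which $\bar f_t-\underline f_t$ is bounded by a constant independent of $t$. The same bound then holds between these sites.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Now let $h$ start from the product measure with marginals $\nu^\vr$ at $i\le0$ and $\nu^\la$ at $i>0$, with $h_0(0)=0$. The identity of Bal\'azs and Nagy \cite[Theorem 4]{BN} reads
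\begin{equation}\label{eq:BN}
(\vr-\la)\,\hat\Prob\{Q(t)>x\}=\Exp h_t(x)-\Exp h_t(x+1)-\la .
\end{equation}
We recall the reason. Let $m(y)$ be the mean of $h_t(x)$ when the initial occupation of the origin is set to $y$. Then $m(y+1)-m(y)$ is the probability of $\{Q(t)>x\}$ given $\eta_0=y$. Summation by parts turns the left-hand side of \eqref{eq:BN} into $\sum_ym(y)\nu^\vr(y)-\sum_ym(y)\nu^\la(y)$. The first sum is $\Exp h_t(x)$. By translation, the second is $\Exp h_t(x+1)+\la$.

Lemma \ref{lem:comp}(c), Doob's inequality and Proposition \ref{prop:rate} give, for each $v$,
\[
\Exp h_t(\fl{vt})=tH_{[\la,\vr]}(v,1)+O(t^{6/7}).
\]
Sum \eqref{eq:BN} over $\fl{vt}\le x<\fl{v't}$, for fixed $v<v'$. Since the probabilities are monotone in $x$, we obtain
\begin{multline*}
\hat\Prob\{Q(t)>v't\}-Ct^{-1/7}\le\frac1{v'-v}\int_v^{v'}\frac{u(s)-\la}{\vr-\la}\,ds\\
\le\hat\Prob\{Q(t)>vt\}+Ct^{-1/7}.
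\end{multline*}
This proves \eqref{eq:weak}. It remains to show that, for any fixed $a<b$, the event
\[
\mathcal O(a,b)=\{\liminf Q(t)/t<a,\ \limsup Q(t)/t>b\}
\]
has probability zero.

Suppose first that $u$ is constant on an open subinterval of $(a,b)$. Choose $a'<b'$ inside that subinterval. The estimate above gives
\[
\hat\Prob\{a'<Q(t)/t\le b'\}\le Ct^{-1/7}.
\]
Let $t_j=(1+\delta)^j$ with $4\delta<b'-a'$. By the Borel--Cantelli lemma, $Q(t_j)/t_j$ visits $(a',b']$ only finitely often. On the other hand, the Poisson bound on the jumps of $Q$ gives $\limsup|Q(t)|/t\le2$ and
\begin{equation}\label{eq:slow}
\limsup_{j\to\infty}\ \sup_{t_j\le t\le t_{j+1}}\Big|\frac{Q(t)}t-\frac{Q(t_j)}{t_j}\Big|\le4\delta\quad\text{a.s.}
\end{equation}
So $Q(t)/t$ crosses $(a',b']$ only finitely often, and $\mathcal O(a,b)$ is a null event.

Otherwise $u$ is strictly decreasing on $(a,b)$. By Assumption \ref{as:reg} this interval contains two regular points, and Theorem \ref{thm:arb} shows that $\mathcal O(a,b)$ is null. A union over rational $a<b$ completes the proof.
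\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:packed}]
The weak limit \eqref{eq:weak} was proved above without Assumption \ref{as:reg}. So it suffices to show that $Q(t)/t$ is Cauchy in probability. By tightness this follows if, for all $a<b$,
\begin{equation}\label{eq:cauchy}
\hat\Prob\{Q(T)\le aT,\ Q(T')\ge bT'\}\to0\qquad(T,T'\to\infty).
\end{equation}
If $u$ is constant on a subinterval of $(a,b)$, the previous proof gives \eqref{eq:cauchy}. We therefore assume that $u$ is strictly decreasing on $(a,b)$, and fix $a<v_1<v_0<v_2<b$.

Take $I=[\omin,\omax]$, $w=w_I$, $H=H_I$, $\kappa=H(\cdot,1)$ and $h_t=S_{0,t}w$. The packed and the empty configurations are frozen, so $G$ vanishes at both endpoints of $I$. Hence $H(x,t)=w(x)$ for $|x|>2t$. Also, for $t\le n$, $h_t=w$ outside an interval around the origin whose mean length is $O(n)$. Proposition \ref{prop:rate} therefore gives
\[
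|h_t(x)-H(x,t)|\le\Ec_n\qquad(x\in\Z,\ t\le n).
\]
Define barriers $h^{\pm,i}$ in the directions $v_i$ as in Section \ref{sec:barriers}, but with $\Theta$ and $\phi$ replaced by $0$. Then \eqref{eq:sand} holds. So do Steps 1 and 4 of Lemma \ref{lem:touch}, with $\Lambda=0$.

For $i=1,2$, strict convexity of $\kappa$ on $(a,b)$ and \eqref{eq:sub} give
\begin{align*}
H(x+v_in,2n)-n\kappa(v_i)&\le2n\kappa\big(\tfrac{v_0+v_i}2\big)-n\kappa(v_i)+w(x-v_0n)\\
&\le n\kappa(v_0)+w(x-v_0n)-cn .
\end{align*}
Thus $h^{-,i}\le h^{+,0}-cn+\Ec_n$ at time $n$, and so at all later times.

Let $D=h^{+,0}-h$. It is V-shaped at time $n$, because the increments of $h_n$ lie in $-I$, and it remains V-shaped. By \eqref{eq:sand},
\[
D\le(h^{+,0}-h^{-,0})+\Ec_n,\qquad D\ge cn-(h^{+,i}-h^{-,i})-\Ec_n\quad(i=1,2).
\]
Each process $h^{+,i}-h^{-,i}$ is at least $-\Ec_n$. By \eqref{eq:step1}, its average along the ray $v_i$ is at most $Cn^{6/7}$.

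Fix $\delta\in(0,1)$. By Markov's inequality, for all large $T$ there is a deterministic integer $t=t(T)\in(T,(1+\delta)T]$ with the following property. With probability at least $1-C\delta^{-1}n^{-1/7}$,
\begin{equation}\label{eq:well}
D_t(x)\ge\min D_t+cn/2\qquad\text{for all }x\notin(\fl{v_1t},\fl{v_2t}).
\end{equation}
Indeed, it suffices to check this at the two endpoints against the value at $\fl{v_0t}$, since $D_t$ is V-shaped.

The height functions $f$ and $f'$ in \eqref{eq:Q} differ from $h$ by at most $\omax-\omin$. The minima of $h^{+,0}_t-f_t$ and $h^{+,0}_t-f'_t$ are nondecreasing, and they are a.s.\ bounded by Step 4 of Lemma \ref{lem:touch}. Their difference is therefore eventually equal to a random constant $\chi\in\{0,1\}$. Let $n$ be large. Once the difference has stabilized, and on the event \eqref{eq:well}, $Q(t)\le v_1t$ forces $\chi=0$ and $Q(t)\ge v_2t$ forces $\chi=1$.

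Choose $\delta$ small, depending only on $v_1-a$ and $b-v_2$. The Poisson bound behind \eqref{eq:slow} shows that, outside events of vanishing probability, $Q(T)\le aT$ implies $Q(t(T))\le v_1t(T)$, and $Q(T')\ge bT'$ implies $Q(t(T'))\ge v_2t(T')$. Hence the limit superior in \eqref{eq:cauchy} is at most $C\delta^{-1}n^{-1/7}$. Letting $n\to\infty$ finishes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACG} A.~Aggarwal, I.~Corwin, and P.~Ghosal. The ASEP speed process. \emph{Adv. Math.}, 422, 2023. arXiv:2204.05395.

\bibitem{ABGM} G.~Amir, O.~Busani, P.~Gon\c{c}alves, and J.B. Martin. The TAZRP speed process. arXiv:1911.06504.

\bibitem{AL} M.~Avellaneda and F.-H. Lin. Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.}, 40:803--847, 1987.

\bibitem{BGRS} C.~Bahadoran, H.~Guiol, K.~Ravishankar, and E.~Saada. Euler hydrodynamics of one-dimensional attractive particle systems. \emph{Ann. Probab.}, 34:1339--1369, 2006.

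\bibitem{BKS} M.~Bal\'azs, J.~Komj\'athy, and T.~Sepp\"al\"ainen. Microscopic concavity and fluctuation bounds in a class of deposition processes. arXiv:0808.1177.

\bibitem{BN} M.~Bal\'azs and A.L. Nagy. How to initialize a second class particle? \emph{Ann. Probab.}, 45, 2017. arXiv:1510.04870.

\bibitem{BNTT} M.~Bal\'azs, A.L. Nagy, B.~T\'oth, and I.~T\'oth. Coexistence of shocks and rarefaction fans: complex phase diagram of a simple hyperbolic particle system. \emph{J. Stat. Phys.}, 165:115--125, 2016.

\bibitem{BD} A.~Bufetov and A.~Dordzhiev. Second-class particle in ASEP. Rarefaction fan. arXiv:2611.23191.

\bibitem{CP} E.~Cator and L.P.R. Pimentel. Busemann functions and the speed of a second class particle in the rarefaction fan. \emph{Ann. Probab.}, 41, 2013. arXiv:1008.1812.

\bibitem{Ch} S.~Chatterjee. Superconcentration in surface growth. arXiv:2103.09199.

\bibitem{CT} C.~Cocozza-Thivent. Processus des misanthropes. \emph{Z. Wahrsch. Verw. Gebiete}, 70:509--523, 1985.

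\bibitem{CL} M.G. Crandall and P.-L. Lions. Two approximations of solutions of Hamilton--Jacobi equations. \emph{Math. Comp.}, 43:1--19, 1984.

\bibitem{DH} M.~Damron and J.~Hanson. Busemann functions and infinite geodesics in two-dimensional first-passage percolation. \emph{Comm. Math. Phys.}, 325:917--963, 2014.

\bibitem{DHS} H.~Drillick and L.~Haunschmid-Sibitz. The stochastic six-vertex model speed process. arXiv:2408.10186.

\bibitem{FK} P.A. Ferrari and C.~Kipnis. Second class particles in the rarefaction fan. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 31:143--154, 1995.

\bibitem{FMP} P.A. Ferrari, J.B. Martin, and L.P.R. Pimentel. A phase transition for competition interfaces. \emph{Ann. Appl. Probab.}, 19:281--317, 2009.

\bibitem{FP} P.A. Ferrari and L.P.R. Pimentel. Competition interfaces and second class particles. \emph{Ann. Probab.}, 33:1235--1254, 2005.

\bibitem{Go} P.~Gon\c{c}alves. On the asymmetric zero-range in the rarefaction fan. \emph{J. Stat. Phys.}, 154:1074--1095, 2014.

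\bibitem{Ho} C.~Hoffman. Geodesics in first passage percolation. \emph{Ann. Appl. Probab.}, 18:1944--1969, 2008.

\bibitem{Ke} H.~Kesten. On the speed of convergence in first-passage percolation. \emph{Ann. Appl. Probab.}, 3:296--338, 1993.

\bibitem{Ma} H.~Matano. Nonincrease of the lap-number of a solution for a one-dimensional semilinear parabolic equation. \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.}, 29:401--441, 1982.

\bibitem{MG} T.~Mountford and H.~Guiol. The motion of a second class particle for the TASEP starting from a decreasing shock profile. \emph{Ann. Appl. Probab.}, 15:1227--1259, 2005.

\bibitem{Re91} F.~Rezakhanlou. Hydrodynamic limit for attractive particle systems on $\Z^d$. \emph{Comm. Math. Phys.}, 140:417--448, 1991.

\bibitem{Re} F.~Rezakhanlou. Microscopic structure of shocks in one conservation laws. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 12:119--153, 1995.

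\bibitem{Se99} T.~Sepp\"al\"ainen. Existence of hydrodynamics for the totally asymmetric simple $K$-exclusion process. \emph{Ann. Probab.}, 27:361--415, 1999.

\bibitem{Se01} T.~Sepp\"al\"ainen. Second class particles as microscopic characteristics in totally asymmetric nearest-neighbor $K$-exclusion processes. \emph{Trans. Amer. Math. Soc.}, 353, 2001. arXiv:math/0009040.

\end{thebibliography}

\end{document}
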